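\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{construction}[equation]{Construction}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\s}{\mathfrak{S}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\OEE}{\mathcal{O}_{\mathcal{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Prism}{\mathbf{\Delta}}
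\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

\title{On the local freeness of prismatic $F$-crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact range of weights in which crystalline $\Z_p$-local systems come from prismatic $F$-crystals in vector bundles. Over a $p$-adic ring of integers with ramification index $e$, this holds for all smooth formal schemes and all local systems with Hodge--Tate weights in $[0,r]$ if and only if $e\cdot r\leq p-1$. In particular it fails over the Witt vectors, for every prime $p$, from weight $p$ on. As a geometric application of the method, we show that in a smooth proper family over a connected smooth base, the integral crystalline cohomology of the fibres in characteristic $p$ does not jump in any degree $i$ with $e\cdot i\leq p-1$.
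\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\OK$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with perfect residue field $k$ and ramification index $e$. By a theorem of Bhatt--Scholze \cite{BS23}, lattices in crystalline Galois representations of $K$ are the same as prismatic $F$-crystals in vector bundles on $\Spf(\OK)$.

Now let $\cX$ be a smooth formal scheme over $\OK$. Du--Liu--Moon--Shimizu \cite{DLMS} and Guo--Reinecke \cite{GR} classified the crystalline $\Z_p$-local systems on its generic fibre. The $F$-crystals in their classification are only required to be locally free away from the locus where $p$ and the prismatic ideal both vanish. Following Imai--Kato--Youcis \cite{IKY}, a local system has \emph{prismatically good reduction} if its $F$-crystal is locally free everywhere. This is the condition under which a local system of weights $0$ and $1$ comes from a $p$-divisible group on $\cX$, and it is the one used in applications to integral models of Shimura varieties.

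The condition is not automatic. The example in \cite[Example 3.36]{DLMS}, which goes back to Raynaud--Gabber \cite[\S 6]{dJO} and Vasiu--Zink \cite{VZ}, has weights $0$ and $1$ and lives over a base with $e\geq p$. This leaves the following problem.

\begin{question}\label{main question}
For which pairs $(e,r)$ does every crystalline $\Z_p$-local system with Hodge--Tate weights in $[0,r]$ have prismatically good reduction? Can the property fail at all over an unramified base?
\end{question}

\subsection*{Weights and ramification}
Our main result is a complete answer.

\begin{theorem}[Theorems \ref{local freeness} and \ref{main example}]\label{Thm 1}
Let $r\geq 1$ be an integer.
\begin{enumerate}
\item If $e\cdot r\leq p-1$, then for every smooth formal scheme $\cX$ over $\OK$, every crystalline $\Z_p$-local system on its generic fibre with Hodge--Tate weights in $[0,r]$ has prismatically good reduction.
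\item If $e\cdot r\geq p$, then for $\cX=\Spf(\OK\langle T^{\pm1}\rangle)$ there is a crystalline $\Z_p$-local system of rank $4$, with Hodge--Tate weights in $[0,r]$, which does not have prismatically good reduction.
\end{enumerate}
\end{theorem}

\begin{remark}
\leavevmode
\begin{enumerate}
\item For $e\cdot r<p-1$, part (1) is due to W\"urthen \cite[Proposition 5.3.1]{Wur}. For $r=1$ it is closely related to the purity theorem for $p$-divisible groups in \cite{VZ}; see also Liu--Moon \cite{LM}. Like W\"urthen, we prove it by showing that certain $\Ext$ modules vanish. What we add in this direction is only the boundary case $e\cdot r=p-1$.
\item The main point is part (2). For $e\leq p-1$, and in particular for $\OK=W(k)$, we know of no earlier example in any weight.
\end{enumerate}
\end{remark}

\subsection*{Cohomology in families}
The de Rham Betti numbers of the fibres of a smooth proper family in characteristic $p$ can jump. Deligne--Illusie \cite[\S 4.1]{DI} showed that they do not jump in degrees less than $p$ if the family lifts over a smooth base over $W(k)$. The bound in Theorem \ref{Thm 1} also governs what survives of this when the lift is ramified.

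\begin{theorem}[Theorem \ref{constancy}]\label{Thm 2}
Let $\cY\to\cX$ be a smooth proper morphism, where $\cX$ is a connected smooth formal scheme over $\OK$. Assume $e\cdot i\leq p-1$. As $x$ ranges over the geometric points of $\cX_k$, the following are constant:
\begin{enumerate}
\item the length of $\rH^i_{\crys}(\cY_x/W_n)$ for each $n\geq1$, and in particular the dimension of $\rH^i_{\mathrm{dR}}(\cY_x)$;
\item the elementary divisors of the torsion submodules of $\rH^{i}_{\crys}(\cY_x/W)$ and $\rH^{i+1}_{\crys}(\cY_x/W)$.
\end{enumerate}
\end{theorem}

For $e=1$ the range is that of Deligne--Illusie. The proof makes no use of the degeneration of a spectral sequence.

\subsection*{Algebraic input}
Locally on $\cX$, both positive results are statements about modules over a relative Breuil--Kisin prism $(\s,(E))$, where $\s=R_0[\![u]\!]$. In the given range of heights, a module with a Frobenius structure cannot be supported on a proper closed subset of $\cX_k=\Spec(\s/(p,u))$; see Proposition \ref{annihilator}. Here we use two techniques which Li--Liu \cite[\S 3.1]{LL} developed for $R_0=W(k)$. One compares an annihilator ideal with its Frobenius pullback. The other gains a cohomological degree from the Nygaard filtration. For Theorem \ref{Thm 2} we apply them to the dual of prismatic cohomology, since it is the dual which controls the fibres.

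\subsection*{Example and open questions}
The local system in Theorem \ref{Thm 1} (2) can be written down.

\begin{example}\label{intro example}
Take $e=1$, $r=p$, $\s=W(k)\langle T^{\pm1}\rangle[\![u]\!]$ and $f=T-1$. Let $L$ be the free $\s$-module on $a_1,a_2,m_1,m_2$, with Frobenius
\[
a_1\mapsto E^pa_2,\qquad a_2\mapsto E^{p-1}a_1,\qquad m_1\mapsto m_2,\qquad m_2\mapsto E^pm_1+E^{p-1}(f^{p^2}-f)\,a_1.
\]
We show that $L$ underlies a prismatic $F$-crystal, and that
\[
Q=\{x_1a_1+x_2a_2+y_1m_1+y_2m_2 \mid ux_1+fy_1\equiv x_2+f^py_2\equiv 0 \bmod p\}
\]
is stable under the Frobenius and the descent datum. As a module, $Q$ is the direct sum of $\s^2$ and the module of syzygies of $(p,u,f)$. Hence it is not projective.
\end{example}

As in the example of Raynaud--Gabber, the bad lattice is the kernel of a map from a good one to a $p$-torsion object. In weight one, Dieudonn\'e theory supplies the descent data. In higher weight their existence is a real constraint, and we construct them by hand. At the cost of a larger weight there is also an example of geometric origin: over $W(k)$, it occurs in weight $p^2+1$ on a modular curve (Proposition \ref{elliptic example}).

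We do not know the answers to the following two questions.

\begin{question}
Our examples are isogenous to local systems with prismatically good reduction. Over $W(k)$, is there a crystalline $\Z_p$-local system which is not?
\end{question}

\begin{question}
Is the bound in Theorem \ref{Thm 2} optimal for every $e$?
\end{question}

Section \ref{modules} recalls the classification of crystalline local systems. Section \ref{small height} contains the commutative algebra, which is applied to families in Section \ref{geometric application}. The examples in Section \ref{example section} depend only on Section \ref{modules}.

\subsection*{Notation and Conventions}
The prime $p$ is arbitrary. We write $W=W(k)$ and fix a uniformizer $\pi$ of $\OK$. Its Eisenstein polynomial is $E=u^e+p\theta$, where $\theta\in W[u]$ has degree less than $e$ and $\theta(0)\in W^\times$. Formal schemes are $p$-adic, and the cyclotomic character has Hodge--Tate weight $1$. For a geometric point $x$, crystalline cohomology of $\cY_x$ is taken relative to the Witt vectors of the field of definition of $x$. For an ideal $\mathfrak a$ of an $\mathbb{F}_p$-algebra, $\mathfrak a^{[p]}$ is the ideal generated by the $p$-th powers of its elements.

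\section{Kisin modules and their local systems}\label{modules}

In this section we recall what we need from \cite{DLMS}, and record a way of producing sublattices.

\subsection{Kisin modules}\label{Kisin modules}
Let $R_0$ be a domain which is the $p$-completion of an \'etale algebra over $W[T_1^{\pm1},\dots,T_d^{\pm1}]$, with $R_0/p$ a domain. We call $R=R_0\otimes_W\OK$ \emph{small}. Every smooth formal scheme over $\OK$ is covered by formal spectra of small rings.

Put $\s=R_0[\![u]\!]$, with the Frobenius lift $\varphi$ given by $\varphi(T_j)=T_j^p$ and $\varphi(u)=u^p$. The ring $\s$ is regular, and each of its maximal ideals contains the prime ideal $(p,u)$. It is free over $\varphi(\s)$ on the monomials in $u,T_1,\dots,T_d$ with exponents in $[0,p-1]$. Let $\OEE$ be the $p$-completion of $\s[1/E]$, so that $\OEE/p=(\s/p)[1/u]$.

The prism $(\s,(E))$ covers the final object of the absolute prismatic topos of $R$. Let $\s^{(1)}$ and $\s^{(2)}$ be its double and triple self-products. They are classically $(p,E)$-complete, and they are flat over $\s$ along each structure map \cite[\S 3.1]{DLMS}. Write $p_1,p_2\colon\s\to\s^{(1)}$ for the two structure maps.

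\begin{definition}
A \emph{Kisin module of height $\leq r$} is a finitely generated torsion-free $\s$-module $M$ with a $\varphi$-semilinear endomorphism, such that
\begin{enumerate}
\item $M\otimes_{\s}\OEE$ is projective over $\OEE$, and $M=M[1/p]\cap (M\otimes_{\s}\OEE)$;
\item the cokernel of the linearization $F\colon\varphi^*M\to M$ is killed by $E^r$.
\end{enumerate}
A \emph{descent datum} on $M$ is a Frobenius-equivariant isomorphism $\varepsilon\colon p_2^*M\to p_1^*M$ which satisfies the cocycle condition over $\s^{(2)}$.
\end{definition}

\begin{theorem}[{\cite[Theorems 1.2 and 1.3, Proposition 1.4, \S 3.4]{DLMS}}]\label{classification}
\leavevmode
\begin{enumerate}
\item On a smooth formal scheme over $\OK$, \'etale realization is an anti-equivalence from completed prismatic $F$-crystals to crystalline $\Z_p$-local systems with non-negative Hodge--Tate weights.
\item For small $R$, evaluation on $(\s,(E))$ identifies completed prismatic $F$-crystals with Kisin modules equipped with a descent datum. Those of height $\leq r$ correspond to the local systems with Hodge--Tate weights in $[0,r]$.
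\end{enumerate}
\end{theorem}

By flat descent \cite[Proposition 2.7]{BS23}, a completed $F$-crystal on a small $R$ is a vector bundle exactly when its Kisin module is projective. So a local system has prismatically good reduction if and only if its Kisin modules on small affine opens are projective.

\subsection{Sublattices}

\begin{lemma}\label{sublattice}
Let $L$ be a projective Kisin module of height $\leq r$ with a descent datum $\varepsilon$. Let $\Lambda$ be a finite projective $\OEE/p$-module with isomorphisms $F\colon\varphi^*\Lambda\to\Lambda$ and $\varepsilon_\Lambda\colon p_2^*\Lambda\to p_1^*\Lambda$. Let $\lambda\colon L\to\Lambda$ be an $\s$-linear map which commutes with $F$, satisfies $p_1^*\lambda\circ\varepsilon=\varepsilon_\Lambda\circ p_2^*\lambda$, and is surjective after inverting $u$. Then:
\begin{enumerate}
\item $Q\coloneqq\ker(\lambda)$ is a Kisin module of height $\leq r$, and $\varepsilon$ restricts to a descent datum on $Q$;
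\item $Q$ is projective over $\s$ if and only if $\lambda(L)$ is projective over $\s/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The module $Q\otimes\OEE$ is the kernel of the surjection $L\otimes\OEE\to\Lambda$, whose target has projective dimension at most $1$ over $\OEE$. Hence it is projective. An element of $Q[1/p]\cap(Q\otimes\OEE)$ lies in $L[1/p]\cap(L\otimes\OEE)=L$ and is killed by $\lambda$, so it lies in $Q$.

Clearly $Q$ is stable under Frobenius. Given $x\in Q$, write $E^rx=F(y)$ with $y\in\varphi^*L$. Then $F(\varphi^*\lambda(y))=0$, so $y$ lies in $\ker(\varphi^*\lambda)=\varphi^*Q$. This bounds the height. By flatness we have $p_j^*Q=\ker(p_j^*\lambda)$, so $\varepsilon$ carries $p_2^*Q$ isomorphically onto $p_1^*Q$. The cocycle condition is inherited from $L$, because $\s^{(2)}$ is flat over $\s$.

(2): The module $Q$ is projective if and only if $\lambda(L)=L/Q$ has projective dimension at most $1$ over $\s$. Now apply the Auslander--Buchsbaum formula over the regular rings $\s$ and $\s/p$.
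\end{proof}

\section{Modules of small height}\label{small height}

\subsection{Structure of annihilators}

\begin{lemma}\label{ideals}
Let $S$ be a regular local $\mathbb{F}_p$-algebra with a regular system of parameters $u,x_1,\dots,x_d$. Let $0\leq h\leq p-1$, and let $\mathfrak a\neq S$ be an ideal with $u^h\mathfrak a\subset\mathfrak a^{[p]}$. Then either $\mathfrak a=0$, or $\mathfrak a=(u)$ and $h=p-1$.
\end{lemma}

\begin{proof}
Put $\mathfrak x=(x_1,\dots,x_d)$. Suppose $\mathfrak a\subset(u)+\mathfrak x^\nu$, as is the case for $\nu=1$. Then
\[
u^{p-1}\mathfrak a\subset\mathfrak a^{[p]}\subset(u^p)+\mathfrak x^{p\nu}.
\]
Since $u$ is a nonzerodivisor on $S/\mathfrak x^{p\nu}$, we get $\mathfrak a\subset(u)+\mathfrak x^{p\nu}$. Iterating and using Krull's intersection theorem, we find $\mathfrak a=u\mathfrak b$ for some ideal $\mathfrak b$. The hypothesis now reads $\mathfrak b\subset u^{p-1-h}\,\mathfrak b^{[p]}$. By Nakayama's lemma $\mathfrak b=0$, unless $\mathfrak b=S$ and $h=p-1$.
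\end{proof}

In the next statement we allow $R_0=W[\![t]\!]$ with $\varphi(t)=t^p$, as well as the rings of \S\ref{Kisin modules}. The inclusion \eqref{Ann inclusion} and the computation for part (2) are adapted from \cite[Proposition 3.1 and Theorem 3.3]{LL}.

\begin{proposition}\label{annihilator}
Assume $e\cdot r\leq p-1$. Let $N$ be a finitely generated module over $\s=R_0[\![u]\!]$ such that multiplication by $E^r$ on $\varphi^*N$ factors through a quotient of $N$.
\begin{enumerate}
\item If the localization $N_{(p,u)}$ vanishes, then $N=0$.
\item If $N$ is killed by a power of $u$, then it is killed by $(p,u)$. Moreover $N=0$ unless $e\cdot r=p-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I=\Ann(N)$. Since $\varphi$ is flat, the annihilator of $\varphi^*N$ is $\varphi(I)\s$. Any quotient of $N$ is killed by $I$, so the hypothesis gives
\begin{equation}\label{Ann inclusion}
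E^r\cdot I\subset\varphi(I)\s.
\end{equation}
Thus the image $\mathfrak a$ of $I$ in $\s/p$ satisfies $u^{er}\mathfrak a\subset\mathfrak a^{[p]}$, and Lemma \ref{ideals} applies at every maximal ideal containing $\mathfrak a$.

In the situation of (1), the ideal $\mathfrak a$ is not contained in the prime $(u)$. By the lemma no maximal ideal contains $\mathfrak a$. As $p$ lies in the Jacobson radical of $\s$, we get $I=\s$.

In the situation of (2), the ideal $\mathfrak a$ contains a power of $u$. If $e\cdot r<p-1$, the lemma again gives $I=\s$. Assume $e\cdot r=p-1$. The lemma then gives $u\in\mathfrak a$, so $u-px\in I$ for some $x\in\s$. By \eqref{Ann inclusion}, the ideal $\varphi(I)\s$ contains
\[
z\coloneqq E^r(u-px)\equiv u^p+p\,(r\theta u^{p-e}-xu^{p-1}) \mod p^2.
\]
Expand elements of $\s$ in the monomial basis over $\varphi(\s)$. For $0\leq j\leq p-1$, define $\psi_j(y)\in\s$ by requiring that $\varphi(\psi_j(y))$ be the coefficient of the monomial $u^j$ in $y$. The maps $\psi_j$ are additive, they send $\varphi(I)\s$ into $I$, and $\psi_0(u\s)\subset u\s$.

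Since $p-e\geq1$, the element $\psi_0(z)\in I$ is congruent modulo $p^2$ to a unit times $u$. Hence we could have chosen $x\in p\s$. With such a choice,
\[
\psi_{p-e}(z)\equiv p\cdot r\cdot\varphi^{-1}(\theta(0))\mod p^2.
\]
As $1\leq r\leq p-1$, this element of $I$ is $p$ times a unit. Therefore $p\in I$, and then $u\in I$.
\end{proof}

\subsection{Local freeness}

\begin{theorem}\label{local freeness}
If $e\cdot r\leq p-1$, then every Kisin module of height $\leq r$ is projective. Consequently Theorem \ref{Thm 1} (1) holds.
\end{theorem}

\begin{proof}
Let $M$ be such a module. The map $F\colon\varphi^*M\to M$ goes between torsion-free modules of the same rank and has torsion cokernel, so it is injective. Thus $V\coloneqq E^rF^{-1}$ is a map $M\to\varphi^*M$ with $VF=E^r$.

Fix $j\geq1$ and let $N=\Ext^j_{\s}(M,\s)$. By flatness $\varphi^*N=\Ext^j_{\s}(\varphi^*M,\s)$, so multiplication by $E^r$ on $\varphi^*N$ factors through $N$. The equality $M=M[1/p]\cap(M\otimes\OEE)$ shows that $E$ is a nonzerodivisor on $M/p$. Hence $M$ becomes free over the two-dimensional regular local ring $\s_{(p,u)}$, and $N_{(p,u)}=0$. Proposition \ref{annihilator} (1) gives $N=0$. Since $\s$ is regular and $j\geq1$ was arbitrary, $M$ is projective. The last sentence follows from Theorem \ref{classification}.
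\end{proof}

\subsection{Torsion modules}
The modules which arise from cohomology may have $u$-torsion. The following statement is tailored to them.

\begin{proposition}\label{torsion modules}
Let $\s=W[\![t,u]\!]$ and assume $e\cdot r\leq p-1$. Let $D$ be a finitely generated $\s$-module killed by a power of $p$. Let $D\to D'$ be a surjection whose kernel is killed by a power of $u$, and suppose that multiplication by $E^r$ on $\varphi^*D$ factors through $D'$. Then $D[u]$ and $D/uD$ are $t$-torsion free.
\end{proposition}

\begin{proof}
Let $N=D[u^\infty]$ and $\overline D=D/N$. Then $N'\coloneqq D'[u^\infty]$ is the image of $N$, and $D'/N'=\overline D$. By flatness of $\varphi$ we have $(\varphi^*D)[u^\infty]=\varphi^*N$. It follows that multiplication by $E^r$ on $\varphi^*N$ factors through $N'$, and that multiplication by $E^r$ on $\varphi^*\overline D$ factors through $\overline D$.

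First we treat $\overline D$. Since $u$ is a nonzerodivisor on it, the modules $\Ext^j_{\s}(\overline D,\s)$ with $j\geq2$ vanish at the prime $(p,u)$. As in the previous proof, Proposition \ref{annihilator} (1) shows that they are zero. So $\overline D$ is either zero or a Cohen--Macaulay module with support $V(p)$. In the second case $u,t$ is a regular sequence on it. In both cases $\overline D/u\overline D$ is $t$-torsion free.

Next we treat $N$, which we may assume to be nonzero. By Proposition \ref{annihilator} (2) we have $e\cdot r=p-1$, and $N$ and $N'$ are modules over $k[\![t]\!]$. Let $N^{(p)}$ be the pullback of $N$ along the Frobenius of $k[\![t]\!]$. Then $\varphi^*N=N^{(p)}\otimes_kk[u]/(u^p)$, and $E^r$ acts on it as $u^{p-1}$. The image of $N'\to\varphi^*N$ contains $u^{p-1}\varphi^*N$ and is killed by $u$, so it equals $u^{p-1}\varphi^*N\cong N^{(p)}$.

We obtain a surjection $N\to N^{(p)}$ of $k[\![t]\!]$-modules of the same rank. Its kernel is torsion, so it is surjective on torsion submodules. The torsion of $N^{(p)}$ has $p$ times the length of the torsion of $N$. Hence $N$ is $t$-torsion free.

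We conclude by noting that $D[u]=N$, and that $D/uD$ is an extension of $\overline D/u\overline D$ by $N$.
\end{proof}

\section{Geometric application}\label{geometric application}

\subsection{The dual of prismatic cohomology}
In this subsection $\s=W[\![t,u]\!]$, and $\cY$ is a smooth proper formal scheme over $\s/E=\OK[\![t]\!]$. Its prismatic cohomology $C\coloneqq\RG_{\Prism}(\cY/\s)$ is a perfect complex. By the Hodge--Tate comparison, it has Tor-amplitude in degrees $\geq0$ \cite[Theorem 1.8]{BS22}.

We recall the Nygaard filtration \cite[Theorem 1.16 and \S 15]{BS22}, \cite[\S\S 5.1--5.2]{BL}. It is a complete decreasing filtration $\Fil^\bullet_{\mathrm N}$ of the complex of sheaves $\varphi^*\Prism_{\cY/\s}$, compatible with the $E$-adic filtration of $\s$. The Frobenius maps it to the $E$-adic filtration of $\Prism_{\cY/\s}$. The resulting divided Frobenius $\varphi_i\colon\Fil^i_{\mathrm N}\to\Prism_{\cY/\s}$ identifies $\mathrm{gr}^i_{\mathrm N}$ with $\tau^{\leq i}(\Prism_{\cY/\s}/E)$. Put $C_i=\RG(\cY,\Fil^i_{\mathrm N})$. Multiplication by $E^i$ on $\varphi^*C$ then factors through $C_i$.

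\begin{notation}
Fix $n\geq1$. For a perfect complex $P$ over $\s$, write $P^\vee=\RHom_{\s}(P,\s/p^n)$. Set $D_i=\rH^{-i}(C^\vee)$ and $D'_i=\rH^{-i}(C_i^\vee)$. Note that $D_i=0$ for $i<0$.
\end{notation}

The next lemma is a dual form of the injectivity used in the proof of \cite[Proposition 3.1]{LL}.

\begin{lemma}\label{Nygaard}
For $i\geq0$, the map $D_i\to D'_i$ induced by $\varphi_i$ is surjective, and its kernel is killed by a power of $u$.
\end{lemma}

\begin{proof}
The cone of $\varphi_i$ on $\cY$ has a complete filtration with graded pieces $\tau^{>j}(\Prism_{\cY/\s}/E)$ for $j\geq i$, and these vanish for large $j$. By the Hodge--Tate comparison, the cone $Z$ of $C_i\to C$ is therefore a finite iterated extension of complexes $\RG(\cY,\Omega^j)[-j]$ with $j>i$, where $\Omega^j$ denotes forms relative to $\s/E$. Each of these is represented by a bounded complex of finite free $\s/E$-modules in degrees $\geq i+1$.

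Since $(\s/E)^\vee\cong\s/(p^n,E)[-1]$, the complex $Z^\vee$ has cohomology only in degrees $\leq-i$. This cohomology is killed by $p^n$ and by a power of $E$, hence by a power of $u$. The lemma follows from the exact sequence
\[
\rH^{-i}(Z^\vee)\to D_i\to D'_i\to\rH^{-i+1}(Z^\vee)=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{no t-torsion}
If $e\cdot i\leq p-1$, then the $W_n[\![t]\!]$-module $H_i\coloneqq\rH^{-i}(C^\vee\otimes^{\mathbb L}_{\s}\s/u)$ is $t$-torsion free.
\end{proposition}

\begin{proof}
Let $0\leq j\leq i$. We have $\varphi^*D_j=\rH^{-j}((\varphi^*C)^\vee)$, so multiplication by $E^j$ on this module factors through $D'_j$. By Lemma \ref{Nygaard} and Proposition \ref{torsion modules}, the modules $D_j/uD_j$ and $D_j[u]$ are $t$-torsion free. Now use the exact sequence $0\to D_i/uD_i\to H_i\to D_{i-1}[u]\to0$.
\end{proof}

\subsection{Crystalline cohomology of the fibres}

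\begin{theorem}\label{constancy}
Let $\cY\to\cX$ be smooth and proper, with $\cX$ connected and smooth over $\OK$, and assume $e\cdot i\leq p-1$. Then for each $n\geq1$, the length of $\rH^i_{\crys}(\cY_x/W_n)$ is independent of the geometric point $x$ of $\cX_k$. The same holds for the elementary divisors of the torsion of $\rH^j_{\crys}(\cY_x/W)$ for all $j\leq i+1$.
\end{theorem}

\begin{proof}
The length depends only on the image of $x$ in the irreducible scheme $\cX_k$. We compare it with the length at the generic point. There are an algebraically closed extension $k'$ of $k$ and a $k$-morphism $\Spec(k'[\![t]\!])\to\cX_k$ which sends the closed point to the image of $x$ and the generic point to the generic point. Replacing $\OK$ by $\OK\otimes_WW(k')$ does not change $e$, so we may assume $k'=k$. By smoothness the morphism lifts to $\Spf(\OK[\![t]\!])\to\cX$. Pulling back $\cY$ puts us in the setting of the previous subsection.

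Let $\kappa$ be either the residue field of $k[\![t]\!]$ or an algebraic closure of its fraction field. The map $k[\![t]\!]\to\kappa$ lifts to a map of prisms $(\s,(E))\to(W(\kappa),(p))$ with $u\mapsto0$. By base change and the crystalline comparison \cite[Theorem 1.8]{BS22}, the complex $C\otimes^{\mathbb L}_{\s}W_n(\kappa)$ is a Frobenius twist of $\RG_{\crys}(\cY_\kappa/W_n(\kappa))$. Since $W_n(\kappa)$ is self-injective, the length of $\rH^i_{\crys}(\cY_\kappa/W_n(\kappa))$ equals that of
\[
\rH^{-i}\big(C^\vee\otimes^{\mathbb L}_{\s}W(\kappa)\big).
\]

At the closed point this module is $H_i/tH_i$, because $H_{i-1}$ is $t$-torsion free by Proposition \ref{no t-torsion}. At the generic point its length is that of the localization $(H_i)_{(p)}$, because $W[\![t]\!]_{(p)}\to W(\kappa)$ is an extension of discrete valuation rings with the same uniformizer. For any finitely generated $W_n[\![t]\!]$-module $H$ we have
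\[
\ell(H/tH)-\ell(H[t])=\ell(H_{(p)}),
\]
as both sides are additive and they agree on $k$ and on $k[\![t]\!]$. Since $H_i[t]=0$, the two lengths are equal.

For the last statement, let $b_j$ be the rank of $\rH^j_{\crys}(\cY_x/W)$, and let $c_j(n)$ be the length of its $p^n$-torsion. The length of $\rH^j_{\crys}(\cY_x/W_n)$ is $nb_j+c_j(n)+c_{j+1}(n)$. We have shown that this is independent of $x$ for all $j\leq i$. The functions $c_j$ are bounded and $c_0=0$. So $b_0,\dots,b_i$ are independent of $x$, and by induction so are $c_1,\dots,c_{i+1}$. The function $c_j$ determines the elementary divisors.
\end{proof}

\section{Examples}\label{example section}

Throughout this section $R$ is small of relative dimension $d\geq1$, and $\s=R_0[\![u]\!]$. In \S\ref{crystal} and \S\ref{bad lattice} we fix $r$ with $e\cdot r\geq p$. We also fix $f\in R_0$ whose image in $R_0/p$ is neither zero nor a unit. For $R_0=W\langle T^{\pm1}\rangle$ one may take $f=T-1$.

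\subsection{An $F$-crystal of rank four}\label{crystal}

\begin{construction}\label{L}
Put
\[
g\coloneqq u^{p(er-p)}f^{p^2}-u^{e-1}f.
\]
This is an element of $\s$ because $e\cdot r\geq p$. Let $L$ be the free $\s$-module with basis $a_1,a_2,m_1,m_2$ and Frobenius
\[
\varphi(a_1)=E^ra_2,\qquad\varphi(a_2)=E^{r-1}a_1,\qquad\varphi(m_1)=m_2,\qquad\varphi(m_2)=E^rm_1+E^{r-1}g\,a_1.
\]
Since $E^rm_1=\varphi(m_2)-g\,\varphi(a_2)$, this is a Kisin module of height $\leq r$.
\end{construction}

We shall find a descent datum on $L$ by a contraction argument. Arguments of this kind are familiar in height one; see \cite[\S 5.2]{ALB} and \cite{Ito}.

\begin{notation}
Let $B$ be $\s^{(1)}$ or $\s^{(2)}$, with prismatic ideal $I$. Let $\sigma,\tau\colon\s\to B$ be two of the structure maps. For $x\in\s$ we write $x$ for $\sigma(x)$ and $x'$ for $\tau(x)$. Thus $I=EB=E'B$. Define the ideal
\[
J=J(B)\coloneqq\{b\in B\mid\varphi^n(b)\in I\text{ for all }n\geq1\}.
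\]
It is closed in the $(p,E)$-adic topology and stable under $\varphi$. The maps $\s^{(1)}\to\s^{(2)}$ send $J(\s^{(1)})$ into $J(\s^{(2)})$.
\end{notation}

\begin{lemma}\label{J}
\leavevmode
\begin{enumerate}
\item We have $\varphi(J)\subset EJ$, and $x'-x\in EJ$ for all $x\in\s$.
\item We have $\varphi^n(J)\subset(p,E)^nJ$ for all $n\geq1$, and $1+J$ is a subgroup of $B^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that $J\cap I=EJ$. For $n\geq1$, the image of $\varphi^n(E)$ in $\OK$ is $\pi^{ep^n}$ plus $p$ times a unit, hence is $p$ times a unit. Also $B/I$ is $p$-torsion free, being flat over $R$. So $\varphi^n(Eb)\in I$ implies $\varphi^n(b)\in I$, which proves the claim.

By definition $\varphi(J)\subset J\cap I$. The maps $\sigma$ and $\tau$ commute with $\varphi$ and agree modulo $I$, so $x'-x\in J\cap I$. This gives (1). The first half of (2) follows by induction, as $\varphi(E)\in(p,E)$. Finally, $b\in J$ satisfies $b^p\equiv\varphi(b)\equiv0$ modulo $(p,E)$. So $1+b$ is a unit, and its inverse $1-b(1+b)^{-1}$ lies in $1+J$.
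\end{proof}

In particular $E'=wE$ for a unique $w\in1+J$. We denote the basis of $\sigma^*L$ by $a_j,m_j$, and that of $\tau^*L$ by $a'_j,m'_j$.

\begin{proposition}\label{descent datum}
There is a unique Frobenius-equivariant map $\varepsilon\colon\tau^*L\to\sigma^*L$ of the form
\[
\varepsilon(a'_j)=\alpha_ja_j,\qquad\varepsilon(m'_j)=\beta_jm_j+\gamma_ja_j\qquad(j=1,2),
\]
with $\alpha_j,\beta_j\in1+J$ and $\gamma_j\in J$. For $(\sigma,\tau)=(p_1,p_2)$ it is a descent datum on $L$.
\end{proposition}

\begin{proof}
Evaluate $\varepsilon\circ\varphi=\varphi\circ\varepsilon$ on the four basis vectors, and cancel powers of the nonzerodivisor $E$. Equivariance turns out to be equivalent to the equations
\begin{gather}
w^r\alpha_2=\varphi(\alpha_1),\qquad w^{r-1}\alpha_1=\varphi(\alpha_2),\qquad\beta_2=\varphi(\beta_1),\qquad w^r\beta_1=\varphi(\beta_2),\label{diagonal}\\
\gamma_2=E^r\varphi(\gamma_1),\qquad w^rE\gamma_1=\varphi(\beta_2)\,g-\varphi(\alpha_2)\,g'+\varphi(\gamma_2).\label{off diagonal}
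\end{gather}

Eliminating $\alpha_2$ and $\beta_2$ from \eqref{diagonal} leaves
\[
\alpha_1=w^{1-r}\varphi(w)^{-r}\varphi^2(\alpha_1),\qquad\beta_1=w^{-r}\varphi^2(\beta_1).
\]
By Lemma \ref{J} (2), an equation $y=c\,\varphi^2(y)$ with $c\in1+J$ has exactly one solution in $1+J$, namely $\prod_{n\geq0}\varphi^{2n}(c)$. This determines the $\alpha_j$ and $\beta_j$.

By Lemma \ref{J} (1), both $\varphi(\alpha_2)$ and $\varphi(\beta_2)$ lie in $1+EJ$, and $g-g'\in EJ$. So we can write
\[
\varphi(\beta_2)\,g-\varphi(\alpha_2)\,g'=w^rE\,b\qquad\text{with }b\in J.
\]
Eliminating $\gamma_2$ from \eqref{off diagonal} leaves
\[
\gamma_1=b+\Theta(\gamma_1),\qquad\text{where }\ \Theta(y)\coloneqq w^{-r}\varphi(E)^r\cdot\frac{\varphi^2(y)}{E}.
\]
The operator $\Theta\colon J\to J$ is $\varphi^2$-semilinear and has image in $\varphi(E)J$. Hence $\Theta^n(J)\subset(p,E)^nJ$, and there is at most one solution. The series $\sum_{n\geq0}\Theta^n(b)$ converges to an element of $J$. Its sum is a solution, as one checks after multiplying by $E$, using the continuity of $\varphi$.

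Maps of the stated form are isomorphisms. They are stable under composition, and under base change along the maps $\s^{(1)}\to\s^{(2)}$. So the cocycle condition follows from uniqueness over $\s^{(2)}$.
\end{proof}

\subsection{A lattice which is not locally free}\label{bad lattice}
Let $\Lambda$ be the free $\OEE/p$-module on $a_1,a_2$, with Frobenius and descent isomorphism given by the same formulas as for $L$:
\[
\varphi(a_1)=u^{er}a_2,\qquad\varphi(a_2)=u^{e(r-1)}a_1,\qquad\varepsilon_\Lambda(a'_j)=\alpha_ja_j.
\]
Consider the elements $\mu_1=f/u$ and $\mu_2=u^{er-p}f^p$ of $\OEE/p$, and define
\[
\lambda\colon L\to\Lambda,\qquad\lambda(a_j)=a_j,\qquad\lambda(m_j)=\mu_ja_j.
\]
Modulo $p$ we have $\mu_2=u^{er}\mu_1^p$ and $g=\mu_2^p-u^e\mu_1$. These two identities say that $\lambda$ commutes with Frobenius.

\begin{lemma}\label{compatibility}
We have $p_1^*\lambda\circ\varepsilon=\varepsilon_\Lambda\circ p_2^*\lambda$.
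\end{lemma}

\begin{proof}
We work in $\overline B=\s^{(1)}/p$. In this ring $\varphi$ is the $p$-th power map, $E=u^e$, and $u$ is a nonzerodivisor in the Jacobson radical. By Lemma \ref{J} we have $u'=vu$ for a unit $v\in1+u^{e-1}J\overline B$, and then $w=v^e$. We observe that
\begin{equation}\label{v and w}
v\equiv w\mod u.
\end{equation}
Indeed, the two elements are equal if $e=1$, and both are congruent to $1$ if $e\geq2$.

The difference $p_1^*\lambda\circ\varepsilon-\varepsilon_\Lambda\circ p_2^*\lambda$ kills $a'_1$ and $a'_2$. It sends $m'_j$ to $\delta_ja_j$, where
\[
\delta_j=\beta_j\mu_j+\gamma_j-\alpha_j\mu'_j\in\overline B[1/u].
\]
We claim that $\delta_1$ lies in $\overline B$. We have
\[
\delta_1=\gamma_1+\frac{v\beta_1f-\alpha_1f'}{vu}.
\]
Modulo $u$, Lemma \ref{J} (1) gives $f'\equiv f$ and $\varphi(\alpha_2)\equiv\varphi(\beta_2)\equiv1$. Then \eqref{diagonal} gives $\alpha_1\equiv w^{1-r}$ and $\beta_1\equiv w^{-r}$. So the numerator is congruent to $w^{-r}f\,(v-w)$, which is zero by \eqref{v and w}. This proves the claim.

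The difference of the two maps commutes with Frobenius. Evaluating on $m'_1$ and $m'_2$, we get
\[
\delta_2=u^{er}\delta_1^p,\qquad w^ru^e\delta_1=\delta_2^p.
\]
Therefore $\delta_1\cdot\big(w^r-u^{e(pr-1)}\delta_1^{p^2-1}\big)=0$. By the claim, the second factor is a unit of $\overline B$. Hence $\delta_1=0$, and then $\delta_2=0$.
\end{proof}

\begin{theorem}\label{main example}
The module $Q=\ker(\lambda)$ is the Kisin module of a crystalline $\Z_p$-local system of rank $4$ on the generic fibre of $\Spf(R)$, with Hodge--Tate weights in $[0,r]$. It is not projective. Consequently Theorem \ref{Thm 1} (2) holds.
\end{theorem}

\begin{proof}
Proposition \ref{descent datum} and Lemma \ref{compatibility} verify the hypotheses of Lemma \ref{sublattice}. So $Q$ is a Kisin module of height $\leq r$ with a descent datum, and it has rank $4$ since it contains $pL$. Theorem \ref{classification} gives the local system.

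Since $\mu_2\in\s/p$, we have
\[
\lambda(L)=u^{-1}(u,f)\cdot a_1\ \oplus\ (\s/p)\cdot a_2,
\]
where $(u,f)$ is the ideal of $\s/p$ generated by $u$ and $f$. By the choice of $f$, this is a proper ideal of height $2$. It is therefore not projective over $\s/p$, and we conclude by Lemma \ref{sublattice} (2).
\end{proof}

\subsection{An example from elliptic curves}
Lastly we give an example of geometric origin. It has larger weight, but its descent datum comes for free. It applies, with $\OK=W$, to a small neighbourhood of a supersingular point on a modular curve of level prime to $p$.

\begin{proposition}\label{elliptic example}
Let $\mathcal A$ be an elliptic curve over a small ring $R$ which has both ordinary and supersingular fibres in characteristic $p$. Let $V$ be its rational $p$-adic Tate module. Then $V\otimes\mathrm{Sym}^{p^2}V$ contains a $\Z_p$-lattice which does not have prismatically good reduction.
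\end{proposition}

\begin{proof}
The module $M=\rH^1_{\Prism}(\mathcal A/\s)$ is a projective Kisin module of rank $2$ and height $\leq1$ with a descent datum \cite[\S 4.5]{ALB}. It corresponds to the Tate module of $\mathcal A$. Let $\Gamma^{p^2}M$ be its $p^2$-th divided power. Then $L=M\otimes\Gamma^{p^2}M$ is a projective Kisin module of height $\leq p^2+1$ with a descent datum, and it corresponds to a lattice in $V\otimes\mathrm{Sym}^{p^2}V$.

There is a natural surjection $\rho\colon\Gamma^{p^2}M\to(\varphi^2)^*M/p$, dual to the inclusion of $p^2$-th powers in the symmetric power of the dual of $M/p$. Let $F^2\colon(\varphi^2)^*M\to M$ be the second iterate of Frobenius. By naturality, the map
\[
\lambda\colon L\to\big(\textstyle\bigwedge^2M\big)/p,\qquad x\otimes y\mapsto x\wedge F^2(\rho(y))
\]
commutes with Frobenius and with the descent data. Its image is $\mathfrak b\cdot(\bigwedge^2M)/p$, where $\mathfrak b\subset\s/p$ is the ideal generated by the matrix coefficients of $F^2$. This ideal contains a power of $u$, since $F$ is invertible after inverting $E$.

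At a geometric point $x$ of $\Spec(\s/(p,u))$, the fibre of $M$ is a Frobenius twist of $\rH^1_{\mathrm{dR}}(\mathcal A_x)$. The square of Frobenius vanishes on it exactly when $\mathcal A_x$ is supersingular. Thus $\mathfrak b$ is a proper ideal which contains a power of $u$ and is not contained in $(u)$. It has height at least $2$, so it is not projective. Now apply Lemma \ref{sublattice} with $\Lambda=(\bigwedge^2M)\otimes\OEE/p$, followed by Theorem \ref{classification}.
\end{proof}

\end{document}
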